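\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\bb}{\bar{\mathfrak{b}}}
\newcommand{\bu}{\bar{\mathfrak{u}}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sh}{\mathsf{h}}
\newtheorem{theorem}{Theorem}
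\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\numberwithin{equation}{section}

\begin{document}
\title[Whittaker--Fourier coefficients]{Whittaker--Fourier coefficients of cusp forms on even orthogonal and general spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be a generic cuspidal representation of a quasi-split group over a number field. Lapid and Mao conjectured an exact formula relating the Whittaker--Fourier coefficients of $\sigma$ to the Petersson inner product. We prove their conjecture for $\SO_{2n}$ and for $\GSpin_{2n+1}$, with no assumption on the local components. For $\GSpin_{2n}$ we prove it when $\sigma$ is fixed by the outer involution, and in general after summing over the local outer conjugates of $\sigma$. The proof degenerates the Whittaker coefficient of the automorphic descent to the constant term of a residual representation. In the even case these come from two Fourier coefficients of one theta series of weight $1/2$. We also prove strong multiplicity one for the generic spectrum of $\GSpin_{2n+1}$, and its analog up to local outer conjugation for $\GSpin_{2n}$.
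\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a quasi-split general spin group $\GSpin_m$ over a number field $F$, where $m=2n$ (the even case) or $m=2n+1$ (the odd case) and $n\geq2$. Its connected center is $Z=\GL_1$, and $Z\backslash G=\SO_m$. Fix a maximal unipotent subgroup $N$ and a generic character $\psi_N$ of $N(F)\backslash N(\A)$. For a cusp form $\varphi$ put
\[
\cW(\varphi)=\int_{N(F)\backslash N(\A)}\varphi(u)\psi_N^{-1}(u)\,du.
\]
The generic spectrum is the orthogonal complement, in the cuspidal spectrum, of the forms all of whose translates are killed by $\cW$. It is multiplicity free. Let $\sigma$ be one of its irreducible constituents, and let $\omega$ be the unitary character by which $Z(\A)$ acts. Lapid and Mao \cite{LM15} defined a constant $c_\sigma$ by
\begin{align}\label{eq:LM}
\cW(\varphi)\overline{\cW(\varphi')}=c_\sigma^{-1}\frac{\Delta^S(1)}{L^S(1,\sigma,\Ad)}\int^{st}_{N(F_S)}(\varphi,\sigma(u)\varphi')\psi_N(u)\,du,\qquad\varphi,\varphi'\in\sigma.
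\end{align}
Here $S$ is a large finite set of places; $\Delta$ is the $L$-function of the dual motive of $\SO_m$; $\Ad$ is the representation on the Lie algebra of the dual group of $\SO_m$; the inner product is taken for the probability measure; $N(\cO_S)$ has covolume $1$; and the integral is regularized (Section~\ref{ss:stable}).

By Asgari and Shahidi \cite{AS06,AS14}, $\sigma$ transfers to an isobaric sum $\tau=\tau_1\boxplus\dots\boxplus\tau_k$ on $\GL_{2n}(\A)$. In the even case let $\theta$ be the outer involution preserving $Z$ pointwise and preserving $(N,\psi_N)$. The conjecture of Lapid and Mao (\cite{LM15} Conjecture~1.2 and the paragraph after it) is that $c_\sigma=2^{k-1}$, unless $m$ is even and $\sigma^\theta\cong\sigma$, in which case $c_\sigma=2^{k-2}$.

They proved the analogous conjecture for metaplectic groups, under a restriction at the Archimedean places \cite{LM17}. Morimoto \cite{Mo} proved it for unitary groups, and Furusawa and Morimoto \cite{FM} treated $\mathrm{GSp}_4=\GSpin_5$. With the even orthogonal case in mind, Kaplan \cite{Ka14} studied the representation of an odd general spin group induced from $\tau|\det|^{1/2}$, and the distinction of its Langlands quotient by a pair of theta representations. Jo \cite{Jo} reduced the even orthogonal case to a conjectural local identity, and Mao and Wan \cite{MaW} mention ongoing work on the classical groups. Our first result settles this case.

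\begin{theorem}\label{thm:SO}
Let $\sigma$ be an irreducible constituent of the generic spectrum of a quasi-split group $\SO_{2n}$, $n\geq2$. Then $c_\sigma=2^{k-2}$ if $\sigma^\theta\cong\sigma$, and $c_\sigma=2^{k-1}$ otherwise.
\end{theorem}

We deduce it from a formula for all general spin groups. Let $\Sigma$ be the set of irreducible constituents of the generic spectrum of $G$ with the same $\omega$ and $\tau$ as $\sigma$.

\begin{theorem}\label{thm:main}
In the odd case $c_\sigma=2^{k-1}$. In the even case
\[
\sum_{\sigma'\in\Sigma}c_{\sigma'}^{-1}=2^{2-k},
\]
and $c_\sigma=2^{k-2}$ if $\sigma^\theta\cong\sigma$.
\end{theorem}

The set $\Sigma$ is described by the following rigidity theorem.

\begin{theorem}\label{thm:rigid}
In the odd case $\Sigma=\{\sigma\}$. In the even case $\Sigma$ is finite, and for every $\sigma'\in\Sigma$ and every place $v$, $\sigma'_v$ is isomorphic to $\sigma_v$ or to $\sigma_v^\theta$.
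\end{theorem}

For $\omega=1$ rigidity is known, by Jiang and Soudry \cite{JS} in the odd case and by \cite{HKK,HL} in the even case, where it is derived from local converse theorems. We use no converse theorem. Theorems~\ref{thm:main} and~\ref{thm:rigid} do not use the trace formula. Arthur's classification enters only in the second alternative of Theorem~\ref{thm:SO}, where it gives $\Sigma=\{\sigma,\sigma^\theta\}$. We do not prove this last equality for $\GSpin_{2n}$. It is all that is missing from the full conjecture for that group.

We describe the proof. As in \cite{LM17}, we realize $\sigma$ by the descent of Ginzburg, Rallis and Soudry \cite{GRS11}, extended to $G$ by Hundley and Sayag \cite{HS}. In the even case this is a Fourier coefficient of a residual representation $\cE$ of $\GSpin_{4n+1}(\A)$, whose local components are Langlands quotients of the kind studied in \cite{Ka14}. The Rankin--Selberg integral expresses the Whittaker coefficient of the descent through $c_\sigma^{-1}$ and the local Bessel distributions of $\sigma$. One would like to compare it with the Whittaker coefficient of the constant term of $\cE$, which is known. However, the two coefficients belong to different nilpotent orbits, $[2n+1,2n-1,1]$ and $[2n,2n,1]$.

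We place them in a family $\Lambda_d$, $d\in F$, in which $d=0$ corresponds to the constant term. Up to an integral transform, the $\Lambda_d$ are the Fourier coefficients of a theta series $\sum_{a\in F}\Phi(a)\psi(d_0a^2b)$ on $\widetilde{\SL}_2$. Hence $\Lambda_{d_0}$ is asymptotic to $2\Lambda_0$ along a torus. Locally, this torus contracts $G$ to the stabilizer of an isotropic vector. We show that on suitable test vectors, the Bessel distribution of \emph{any} unitary generic representation is asymptotic to the local factor of $\Lambda_0$. The local terms then cancel. What remains is the Tamagawa number $2$ of $\SO_m$, the number $2$ of square roots of $1$, and a factor $2^{-k}$ from the argument $2s$ of the symmetric square $L$-function. The odd case is similar, with a constant function in place of the theta series.

Several ingredients are borrowed. The root exchanges are of the kind used in \cite{GRS11} to prove the nonvanishing of the descent. The passage between two orbits through $\widetilde{\SL}_2$ is the raising procedure of \cite{JLS}, and Jacobi groups play a related role in \cite{Ka14} (Theorem~3). Our test vectors are variants of those of Howe, Rodier \cite{Ro} and M{\oe}glin and Waldspurger \cite{MW}; Archimedean versions of such vectors are central in \cite{NV}. Counting Whittaker functionals on a local descent goes back to \cite{GRS99,JS}.

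Section~\ref{s:prelim} contains notation and the results we quote. The local limit is computed in Section~\ref{s:bessel} and the global one in Section~\ref{s:fourier}. Theorems~\ref{thm:rigid} and~\ref{thm:main} are proved in Sections~\ref{s:jacquet} and~\ref{s:main}, and Section~\ref{s:SO} is devoted to $\SO_{2n}$.

\section{Preliminaries}\label{s:prelim}
\subsection{General notation}
Put $\epsilon=1$ in the even case and $\epsilon=0$ in the odd case, and
\[
l=n-1+\epsilon,\qquad r=n-\epsilon.
\]
Fix a nontrivial character $\psi$ of $F\backslash\A$ and use self-dual measures. Write ${}^gu=gug^{-1}$, also for the adjoint action. Lie algebras are denoted by Gothic letters, and for subgroups containing $Z$ they are taken modulo $Z$. The set $S$ contains the Archimedean and the even places, and all our data are unramified outside $S$. In local statements we omit $F_v$. At an Archimedean place, Lie algebras are regarded as real, representations are smooth of moderate growth, and the parameters $t,T,\lambda$ of the test vectors are positive reals. For a unipotent $u$, $\|u\|$ is a norm of $\log u$. The letter $\kappa$ denotes an exponent which may change from line to line.

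\subsection{The groups}\label{ss:groups}
Let $\V$ be the quadratic space of dimension $4n+\epsilon$ with basis $x_i$ ($-r\leq i\leq l$), $y_i$ ($-l\leq i\leq r$) and, in the even case, $z$. In the odd case put $z=0$. The only nonzero products are $(x_i,y_{-i})=1$ and, in the even case, $(z,z)$. Let $\X$ and $\Y$ be the spans of the $x_i$ and of the $y_i$; the meaning of $\X_{>j}$, etc., is the obvious one. Put $\cG=\GSpin(\V)$. Identify the Lie algebra of $\mathrm{Spin}(\V)$ with $\f o=\wedge^2\V$, where $(a\wedge b)w=(b,w)a-(a,w)b$. It has the invariant form $\langle B,a\wedge b\rangle=(Ba,b)$. Haar measures are those defined by wedges of basis vectors.

Let $P=MU$ and $\bar P=M\bar U$ be the stabilizers of $\Y$ and $\X$. Identify $M$ with $\GL(\Y)\times Z$ so that the Clifford norm of $(a,\zeta)$ is $\zeta^2\det a$. Give $x_i$ and $y_i$ the \emph{weight} $i$, and $z$ the weight $0$. Weight spaces are denoted $\V(j)$, $\f o(j)$, $\f o(\geq j)$, etc. Put $N_M=\exp\f m(>0)$ and $N_+=\exp\f o(>0)$. Let $\sa(t)\in\GL(\Y)$ be the element acting by $t^j$ on $\V(j)$, and let $\sh(\lambda)\in\GL(\Y)$ act by $\lambda$ on $\X$ and by $\lambda^{-1}$ on $\Y$.

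Define $E\in\f m(-1)$ by $Ex_i=x_{i-1}$, $Ey_i=-y_{i-1}$, $Ez=0$, and put
\[
E_d=E+d\,y_0\wedge y_{-1},\qquad\text{so that }E_dx_1=x_0+dy_0.
\]
For $B\in\f o$ write $\psi_B(\exp X)=\psi(\langle B,X\rangle)$.

For $-1\leq j\leq r+1$ let $V_j$ be the unipotent radical of the stabilizer of the flag defined by $x_l,\dots,x_{1-j}$. Put $\W_j=\X_{\leq-j}+\Y_{\geq j}+Fz$ and $H_j=\GSpin(\W_j)$. A vector $w\in\W_j$ defines a character $\psi_w=\psi_B$ of $V_j$, where $B$ maps $x_l\mapsto x_{l-1}\mapsto\dots\mapsto x_{1-j}\mapsto w$. Write $V=V_0$ and $H=H_0$.

Let $G_d$ be the stabilizer of $x_0+dy_0$ in $H$. A basis of $\f g_d$ is given by the wedges of the vectors $x_{-i},y_i$ ($i\geq1$), $z$ and $x_0-dy_0$. We use it to identify the spaces $\f g_d$ with one another. Put
\[
N_d=\exp\f g_d(>0),\qquad\bb_d=\f g_d(\leq0),\qquad R_d=VN_d.
\]
Then $\psi_{E_d}$ is a character of $R_d$, equal to $\psi_E$ on $N_d$. Choose $(z,z)$ and $d_0\in F^*$ such that $(G,N,\psi_N)=(G_{d_0},N_{d_0},\psi_E)$. In the even case $\theta$ is conjugation by $\sh(-1)$. We have
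\begin{align}\label{eq:conj}
{}^\gamma G_d=G,\quad{}^\gamma(tE_d)=E_{d_0}\qquad\text{for }\gamma=\sa(t)\sh(\lambda),\ d=d_0\lambda^2.
\end{align}
The group $G_0$ is not reductive. It contains $\bar U_H=\bar U\cap H$, and $N_0=N'\ltimes U'$ with $N'=N_0\cap M$ and $U'=U\cap H_1$.

The Jacobson--Morozov grading of $E$ gives $x_i$ the \emph{degree} $i+\frac12-\epsilon$ and $y_i$ the degree $i-\frac12+\epsilon$. Let $N^\flat$ be the exponential of the part of $\f o$ of degree $\geq1$. The degree $0$ part of the centralizer of $E$ is the Lie algebra of a group $\SL_2$. Its torus is $\{\sh(\lambda)\}$ modulo $Z$, and its upper unipotent subgroup is $\{\exp(be)\}$, where
\[
e=\sum_{i=0}^{n-1}(-1)^ix_{i+\epsilon}\wedge x_{\epsilon-1-i}.
\]
Its Weyl element $w_0$ normalizes $N_M$ and $N^\flat$, and interchanges $U$ and $\bar U$.

\begin{claim}\label{cl:free}
\begin{enumerate}
\item For all $d$ and $1\ne u\in N_d$, the form $\langle{}^uE,\cdot\rangle$ is nonzero on $\bb_d$.
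\item The map $u\mapsto\langle{}^uE,\cdot\rangle$ is a measure preserving bijection of $N'$ onto the space of forms on $\bb_0$ vanishing on $\bu_H$.
\end{enumerate}
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:free}]
The elements $y_i\wedge x_{-j}$, $0\leq j<i\leq r$, are a basis of $\f n'$, and
$[E,y_i\wedge x_{-j}]=y_i\wedge x_{-j-1}-y_{i-1}\wedge x_{-j}$.
So the differential of the map in (2) is triangular with diagonal entries $\pm1$. The map is homogeneous for the weights, and (2) follows.

Part (1) says that the stabilizer of $\langle E,\cdot\rangle|_{\f g_d}$ in $N_d$ is trivial, which can be checked on the Lie algebra. For $d\ne0$ this form is a regular nilpotent element opposite to $N_d$. For $d=0$ use (2), and note that $\f u'$ has positive degree, so that $\mathrm{ad}\,E$ maps it injectively to $\f u\cap\f h$, the dual of $\bu_H$.
\end{proof}

\subsection{Fourier coefficients}\label{ss:exchange}
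If $\psi_B$ is a character of a unipotent group $R$ and $\xi$ is an automorphic form, put $\cF_{R,B}(\xi)=\int_{R(F)\backslash R(\A)}\xi\psi_B^{-1}$. We write $g\xi$ for the right translate. The twisted Jacquet module of a local representation $\cL$ is $\cL_{R,B}$ or $\cL_{R,\psi_B}$.

We recall root exchange (\cite{GRS11} Lemma~7.1, \cite{GRS99} Lemma~2.2). Let $X$ and $Y$ be abelian unipotent groups on which $\psi_B$ is trivial, and which normalize a unipotent group $C$ and its character $\psi_B$. Assume that $[X,Y]\subset C$ and that $\langle B,[\cdot,\cdot]\rangle$ pairs their Lie algebras perfectly. Then
\begin{align}\label{eq:exchange}
\cF_{CY,B}(\xi)=\int_{Y(\A)}\cF_{CX,B}(y\xi)\,dy,
\end{align}
and symmetrically in $X$ and $Y$. The integrand is a Schwartz function, because for $x\in X(\A)$,
\begin{align}\label{eq:dual}
\cF_{CX,B}(yx\xi)=\psi(\langle B,[\log y,\log x]\rangle)\cF_{CX,B}(y\xi).
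\end{align}
At a finite place the same integral gives $\cL_{CY,B}\cong\cL_{CX,B}$.

\subsection{Stable integrals}\label{ss:stable}
Fix a place. For a function $\alpha$ on $N_d$ put $\alpha_T(u)=\alpha({}^{\sa(T)^{-1}}u)$. Let $L_D$ and $R_D$ denote left and right derivatives.

\begin{lemma}\label{lem:shell}
Let $d$ vary in a compact set and $\alpha$ in a bounded subset of $C_c^\infty(N_d-\{1\})$. For a smooth function $\Phi$ on $G_d$ and $|t|,|T|\geq1$, put $I=\int_{N_d}\Phi\,\alpha_T\,\psi_{tE}$.
\begin{enumerate}
\item At a finite place there is $c$ such that $I=0$ whenever $\Phi$ is left and right invariant under $\exp(\varrho\,\bb_d(\cO))$, with $|\varrho|\leq c^{-1}$ and $|\varrho tT|\geq c$.
\item At an Archimedean place $I\ll_jT^\kappa(tT)^{-j}\sup|L_DR_{D'}\Phi|$ for all $j$, with $\kappa$ independent of $j$. The supremum is over the support of $\alpha_T$ and over monomials $D,D'$ in a basis of $\bb_d$, of total degree $\leq j$.
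\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:shell}]
Since $\sa(T)$ does not expand $\bb_d$, a change of variables reduces us to $T=1$, with $t$ replaced by $tT$. For $Y\in\bb_d$ and $u\in N_d$ write ${}^uY=Y_-+Y_+\in\bb_d+\f n_d$. The vector field on $N_d$ with value $Y_+u$ at $u$ acts on $\Phi|_{N_d}$ as $R_Y-L_{Y_-}$. The derivative of the phase $\langle E,\log u\rangle$ along it is $\langle{}^{u^{-1}}E,Y\rangle$. By Claim~\ref{cl:free}, near each point of the support of $\alpha$ this is nonzero for some $Y$. A partition of unity and $j$ integrations by parts give (2).

At a finite place write $u\exp Y=\exp(Y')u'$ with $Y'\in\bb_d$ and $u'\in N_d$. Let $Y$ vary in $c't^{-1}\bb_d(\cO)$, where $|c'|$ is large and $c$ is much larger. On the support of $\alpha$, the map $u\mapsto u'$ preserves the measure, $\alpha$ and $\Phi$, and multiplies $\psi_{tE}$ by $\psi(t\langle{}^{u^{-1}}E,Y\rangle)$. Averaging over $Y$ gives (1).
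\end{proof}

Let $\Phi$ be a matrix coefficient of an irreducible representation of $G$, and let $\alpha\in C_c^\infty(N)$ equal $1$ near the identity. By the lemma
\[
\int_N^{st}\Phi\psi_N=\lim_{|T|\to\infty}\int_N\Phi\,\alpha_T\,\psi_N
\]
exists and is independent of $\alpha$. It is continuous and $N$-equivariant in both vectors. This is the local integral of \cite{LM15} (Section~2). That is clear at a finite place. At an Archimedean place their integral is defined by writing the representation as induced from essentially square-integrable data, and applying Jacquet integrals. For sections supported in the big cell the integral over $N$ converges absolutely, and equals their expression by Fubini's theorem. The two definitions then agree by the uniqueness of Whittaker functionals.

Let $\sigma_v$ be irreducible, unitary and generic, with $Z$ acting by $\omega_v$. Its Bessel distribution is defined, for $\phi\in C_c^\infty(ZN\backslash G,\omega\psi_N)$, by
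\begin{align}\label{eq:bessel}
\int_N^{st}\Big(\int_{ZN\backslash G}\phi(g)\overline{W(gu)}\,dg\Big)\psi_N(u)\,du=\cB_{\sigma_v}(\phi)\overline{W(1)},
\end{align}
where $W$ runs over the Whittaker model of $\sigma_v$.

\subsection{The descent}\label{ss:descent}
Let $L(s,\tau,\rho)$ be the symmetric square $L$-function in the even case and the exterior square $L$-function in the odd case, twisted by $\omega^{-1}$. By \cite{AS06,AS14}, the $\tau_i$ are distinct unitary cuspidal representations, each $L^S(s,\tau_i,\rho)$ has a pole at $s=1$, and the transfer is compatible with the Archimedean Langlands correspondence. We have $L^S(s,\tau\times\tau^\vee)=L^S(s,\tau,\rho)L^S(s,\sigma,\Ad)$, and the last factor is finite and nonzero at $s=1$. Put
\[
L^*=\lim_{s\to1}(s-1)^kL^S(s,\tau,\rho)/L^S(2,\tau,\rho)\ne0.
\]

Let $\mathrm I(s)$ be the representation of $\cG(\A)$ obtained from $\tau|\det|^s\otimes\omega$ and $P$ by normalized induction. Taking the Whittaker coefficient along $N_M$, we regard its elements as left $(UN_M,\psi_E)$-equivariant functions. Our sections will be factorizable, and outside $S$ spherical with $f_v(1)=1$. Let $\cE(f_s,s)$ be the Eisenstein series of a holomorphic section with $f_{1/2}=f$ (see \cite{La} for smooth sections). We use the following results of \cite{GRS11} (Chapters~2, 3 and~7) and \cite{HS}. When $\omega$ is a square, a twist reduces them to $\omega=1$, the case of \cite{GRS11}.

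\begin{itemize}
\item[(D1)] The limits $\cE(f)=\lim_{s\to1/2}(s-\frac12)^k\cE(f_s,s)$ exist. They form a square-integrable representation $\cE\cong\otimes_v\cL_v$, where $\cL_v$ is the Langlands quotient of $\mathrm I_v(1/2)$. The constant term of $\cE(f)$ along $\bar U$ is the corresponding limit of $\int_{\bar U(\A)}f_s(\bar u\,\cdot)\,d\bar u$. (The other terms involve only some of the $L(2s,\tau_i,\rho)$ and have poles of lower order.)
\item[(D2)] For $\xi\in\cE$, the function $\cD\xi(g)=\cF_{V,E_{d_0}}(g\xi)$ on $G(\A)$ is cuspidal. In the even case $\cF_{V,E_d}$ vanishes on $\cE$ for all $d\in F^*-d_0F^{*2}$.
\end{itemize}

Put $\Lambda_d=\cF_{R_d,E_d}$ and $\ell=\cF_{\bar UN_M,E}$. Thus $\Lambda_{d_0}(\xi)=\cW(\cD\xi)$. By (D1) and the Gindikin--Karpelevich formula,
\begin{align}\label{eq:GK}
\ell(\cE(f))=2^{-k}L^*\prod_{v\in S}\ell_v(f_v),\qquad\ell_v(f_v)=\int_{\bar U}f_v(\bar u)\,d\bar u.
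\end{align}

Define, locally or globally,
\[
\cA f(g)=\int_{V\cap\bar U}f(ug)\psi_{E_{d_0}}^{-1}(u)\,du,\qquad g\in G.
\]
For a cusp form $\varphi$ with character $\omega$ and $\Re s\gg0$, the Rankin--Selberg integral unfolds as
\begin{align}\label{eq:RS}
\int_{Z(\A)G(F)\backslash G(\A)}\cF_{V,E_{d_0}}(g\cE(f_s,s))\overline{\varphi(g)}\,dg=\int_{ZN(\A)\backslash G(\A)}\cA f_s(g)\overline{\cW(g\varphi)}\,dg.
\end{align}
See \cite{GRS11} (Chapter~10) and \cite{ACS}. Cuspidality of $\tau$ is not needed here: the non-open orbits are killed by the character of $V$ or by the cuspidality of $\varphi$, and on the open orbit one applies the mirabolic expansion to the constant term of $\varphi$ along $U'$. If $\varphi\in\sigma'$, the unramified local integral is
$L(s+\frac12,\tau_v\times\sigma_v'^\vee)/L(2s+1,\tau_v,\rho)$ times the volume $\Delta_v(1)^{-1}$ of $\SO_m(\cO_v)$ (\cite{So,Ka12,ACS}).

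Let $\cD_{\sigma'}\xi$ be the orthogonal projection of $\cD\xi$ to $\sigma'$.

\begin{lemma}\label{lem:RS}
Assume that $\cA f_v$ has compact support modulo $ZN$ for all $v\in S$, as does the integrand defining it, and let $\xi=\cE(f)$. Then $\cD\xi$ lies in the closed span of $\Sigma$. If $\sigma'\in\Sigma$ is unramified outside $S$, then
\[
\cW(\cD_{\sigma'}\xi)=\frac{L^*}{2c_{\sigma'}}\prod_{v\in S}\cB_{\sigma'_v}(\cA f_v).
\]
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:RS}]
Take for $f_s$ the flat section, which has the same support as $f$. By \eqref{eq:RS}, $\cD\xi$ lies in the generic spectrum. The local integrals at $S$ are entire, and $L^S(s,\tau\times\sigma'^\vee)$ has a pole of order $k$ at $s=1$ only if $\sigma'\in\Sigma$. This gives the first assertion. Our measure on $Z\backslash G$ is the Tamagawa measure, of total volume $2$. Hence for $\varphi\in\sigma'$ spherical outside $S$,
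\[
(\cD\xi,\varphi)=\frac{L^*L^S(1,\sigma',\Ad)}{2\Delta^S(1)}\int_{ZN(F_S)\backslash G(F_S)}\cA f_S(g)\overline{\cW(g\varphi)}\,dg.
\]
Insert this in \eqref{eq:LM} and use \eqref{eq:bessel}.
\end{proof}

\section{Bessel distributions}\label{s:bessel}
In this section we fix a place $v$, and compare $\cB_{\sigma_v}(\cA f)$ with
\[
\Lambda_{0,v}(f)=\int_{U'}\int_{\bar U}f(\bar uu)\,d\bar u\,du
\]
for a family of sections $f\in\mathrm I_v(1/2)$.

Let $\cQ$ be the stabilizer of $x_l$ in $\cG$. It contains $VH$, $\bar U$ and $N_M$, and $\cQ\cap\GL(\Y)$ is the mirabolic subgroup. The subalgebra $\f s=\bu+(\f q\cap\f m(\leq0))$ is a complement to $\f q\cap(\f u+\f n_M)$ in $\f q$. Fix $\beta\in C_c^\infty(\f s)$, invariant under $\sh(-1)$, whose Fourier transform is nonnegative and positive at $0$. For large $|t|$ define $\phi_t$ on $\cQ$ by
\[
\phi_t(\zeta p\exp(X/t))=\omega(\zeta)\psi_{tE}(p)\beta(X),\qquad\zeta\in Z,\ p\in\cQ\cap UN_M,\ X\in\f s,
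\]
and $\phi_t=0$ elsewhere.

The Kirillov model of $\tau_v$ contains the smooth functions of compact support modulo $N_M$ (\cite{BZ76}, \cite{Ja} Proposition~5). Hence there is a unique $f_t\in\mathrm I_v(1/2)$, supported in $P\bar U$, with $f_t({}^{\sa(t)}g)=\phi_t(g)$ for $g\in\cQ$. At an Archimedean place, the inclusion in $\tau_v$ of the functions with a fixed compact support is continuous, by the closed graph theorem. So each continuous seminorm of $f_t$ is $O(t^\kappa)$.

\begin{proposition}\label{prop:local}
For large $|t|$ and small $\lambda$, the section $\sh(\lambda)f_t$ satisfies the support condition of Lemma~\ref{lem:RS}, and $|\Lambda_{0,v}(f_t)|\gg|t|^{-\kappa}$. For any $\sigma_v$ as in \eqref{eq:bessel},
\[
\frac{\cB_{\sigma_v}(\cA(\sh(\lambda)f_t))}{\Lambda_{0,v}(\sh(\lambda)f_t)}\longrightarrow1\qquad\text{as }|t|\to\infty,\ \lambda\to0.
\]
At an Archimedean place we assume here that $\lambda\geq t^{-c}$ for an arbitrary fixed $c$.
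\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\gamma$ and $d$ be as in \eqref{eq:conj}. Since $\sh(\lambda)$ is central in $M$, we may replace $\sh(\lambda)f_t$ by its multiple $f$ with $f({}^\gamma g)=\phi_t(g)$ on $\cQ$. For any small $d$, including $d=0$, put
\[
\phi_{t,d}(g)=|t|^{\dim V\cap\bar U}\int_{V\cap\bar U}\phi_t(ug)\psi_{tE_d}^{-1}(u)\,du,\qquad g\in G_d.
\]
\begin{claim}\label{cl:support}
The integrand vanishes unless $g\in ZN_d\exp(X/t)$ with $X$ in a fixed compact subset of $\bb_d$. Moreover $\phi_{t,d}(\zeta u\exp(X/t))=\omega(\zeta)\psi_{tE}(u)\beta_{t,d}(X)$, where as $|t|\to\infty$ and $d\to0$, $\beta_{t,d}$ tends in $C_c^\infty(\bb_0)$ to $\beta_0(X)=\int_{\f v\cap\bu}\beta(X+X')\,dX'$.
\end{claim}
The proof is given below. Put
\[
\widehat\beta_0(B)=\int_{\bb_0}\beta_0(X)\psi(-\langle B,X\rangle)\,dX,\qquad\mathcal I=\int_{N_0}\widehat\beta_0({}^uE)\,du.
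\]
By Claim~\ref{cl:free} and homogeneity, the restriction of ${}^uE$ to $\bb_0$ grows at least like a positive power of $\|u\|$. So $\mathcal I$ converges, and it is positive by our choice of $\beta$.

Let $W$ be a Whittaker function of $\sigma_v$ with $W(1)=1$, and $W'(g)=W({}^\gamma g)$. Define
\[
\Phi(g)=|t|^{\dim\bb_d}\int_{ZN_d\backslash G_d}\phi_{t,d}(b)\overline{W'(bg)}\,db,\qquad
\Xi(g)=|t|^{\dim\bar U_H}\int_{\bar U_H}\phi_{t,0}(\bar ug)\,d\bar u.
\]
Changing variables by $\gamma$ gives
\begin{align}\label{eq:jacobian}
\cB_{\sigma_v}(\cA f)=J\int_{N_d}^{st}\Phi\,\psi_{tE},\qquad\Lambda_{0,v}(f)=J\int_{U'}\Xi,
\end{align}
where $J$ is $|t|^{-\dim\bar U}$ times the module of $\gamma$ on $\bu+\f u'$. To see that the same $J$ appears twice, note that $\gamma$ maps the basis of $\f g_d$ to that of $\f g_{d_0}$ with the same scalars as on $\f g_0$, and that
\[
(\f v\cap\bu)\oplus\f g_0=\bu\oplus\f u'\oplus(\f g_0\cap\f m).
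\]
The module of $\gamma$ on $\f g_0\cap\f m$ is $|t|^{r(r+1)/2}$, while $\dim\bb_0\cap\f m=r(r+1)/2$. It remains to show that both integrals in \eqref{eq:jacobian} tend to $\mathcal I$.

Consider the first. The element $\gamma$ is bounded on $\bb_d$. For bounded $u\in N_d$ and $X\in\bb_d$ we have $\exp(X/t)u=u\exp({}^{u^{-1}}X/t)$, whence
\[
W'(\exp(X/t)u)\psi_{tE}^{-1}(u)\longrightarrow\psi(\langle{}^uE,X\rangle).
\]
Thus $\Phi(u)\psi_{tE}(u)\to\widehat\beta_0({}^uE)$, uniformly on compact sets. We control the tails by Lemma~\ref{lem:shell}. At a finite place $\Phi$ is bi-invariant under $\exp(\varrho\,\bb_d(\cO))$ with $|\varrho t|$ bounded below, so only a fixed compact set contributes. At an Archimedean place we claim
\begin{align}\label{eq:Phibound}
L_DR_{D'}\Phi(u)\ll_{D,D'}t^{\deg D}(1+\|u\|)^\kappa,
\end{align}
with $\kappa$ independent of $D$ and $D'$. Indeed, left derivatives fall on $\phi_{t,d}$ and cost $t$ each, while right derivatives replace $W$ by vectors in a bounded set. Let $\delta>0$ be small. If $\|u\|\leq t^\delta$ then ${}^{u^{-1}}X/t$ is small, and the values of $W'$ that occur are bounded. If $\|u\|\geq t^\delta$ they are $O((t\|u\|/\lambda)^\kappa)$ by uniform moderate growth, hence bounded by a fixed power of $\|u\|$. This proves \eqref{eq:Phibound}. By the lemma, the contribution of $\alpha_T$ is $O(T^{-1})$ uniformly in $t$ and $\lambda$. Summing over dyadic $T$, we see that the first integral tends to $\mathcal I$.

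Consider the second. The vector $\mathbf y=y_0\wedge\dots\wedge y_r$ is fixed by $N_0$. If $u\in U'$ and $\phi_{t,0}(\bar uu)\ne0$, then $\bar u^{-1}\mathbf y=u\exp(-X/t)\mathbf y$ with $X$ bounded. The coordinates of $\log\bar u$ are linear functions of $\bar u^{-1}\mathbf y-\mathbf y$, so $t\log\bar u\ll(1+\|u\|)^\kappa$. Therefore
\begin{align}\label{eq:Xibound}
\Xi(u)\ll(1+\|u\|)^\kappa,\qquad\Xi(u)\longrightarrow\int_{\bu_H}\phi_\infty({}^{u^{-1}}X)\,dX,
\end{align}
where $\phi_\infty(X_-+X_+)=\beta_0(X_-)\psi(\langle E,X_+\rangle)$ on $\f g_0=\bb_0+\f n_0$. Now $\phi_\infty(X)$ is the integral of $\widehat\beta_0(B)\psi(\langle B,X\rangle)$ over the affine space of forms $B$ on $\f g_0$ that agree with $E$ on $\f n_0$. This space and its measure are $N_0$-invariant. By Fourier inversion and Claim~\ref{cl:free}(2), the limit in \eqref{eq:Xibound} is $\int_{N'}\widehat\beta_0({}^{u^{-1}u'}E)\,du'$. Its integral over $U'$ is $\mathcal I$.

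It remains to dominate $\Xi$. It is left $(\bar U_HN',\psi_{tE})$-equivariant. Write $u=u'ak'$ by the Iwasawa decomposition of $H_1$, where $u'\in\bar U_HN'$ and $ax_{-i}=a_ix_{-i}$, with $a_0=1$. Then $|a_1\cdots a_r|^{-1}$ is the norm of $u^{-1}(x_{-1}\wedge\dots\wedge x_{-r})$. So there is $\delta>0$ such that
\begin{align}\label{eq:root}
|a_{i-1}/a_i|\gg\|u\|^\delta\qquad\text{for some }1\leq i\leq r.
\end{align}
The quotient $a_{i-1}/a_i$ is the eigenvalue of $a$ on $x_{1-i}\wedge y_i\in\f n'$, and $\langle E,x_{1-i}\wedge y_i\rangle=1$. At a finite place, $\Xi$ is right invariant under $\exp(\varrho\,\f g_0(\cO))$ with $|\varrho t|$ bounded below, so its support in $U'$ is uniformly bounded. At an Archimedean place, differentiate $j$ times along this root vector. This bounds $\Xi(u)$ by $\|u\|^{-\delta'j}$, for some $\delta'>0$, times values at $u$ of functions $t^{-j}R_D\Xi$, where $D$ is a monomial of degree $j$ in $\f g_0$. The functions $t^{-j}R_D\phi_{t,0}$ have the form given in Claim~\ref{cl:support}, with $\beta_{t,0}$ replaced by a bounded family. So the bound in \eqref{eq:Xibound} applies to them with the same $\kappa$, and $\Xi$ decreases rapidly, uniformly in $t$.

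\begin{proof}[Proof of Claim~\ref{cl:support}]
Suppose $ug=\zeta p\exp(X/t)$ as in the definition of $\phi_t$. This is a decomposition in the big cell of $\cG$. Since $VH$ is normalized by the maximal torus, the factors belong to $VH$. Projecting to $H$, we get $g=\zeta p'g'$ with $p'\in H\cap UN_M$ and $g'=1+O(1/t)$. Write $p'\in N_d\exp(y_0\wedge w)$ with $w\in\Y_{>0}+Fz$. The element $g$ fixes $x_0+dy_0$, while $\exp(y_0\wedge w)$ moves this vector by $-w$ modulo $y_0$. Hence $w=O(1/t)$, which is the assertion on the support. For $g=\exp(X/t)$ only $u=\exp(X'/t)$ with $X'$ bounded contribute, and the limit follows from the Campbell--Hausdorff formula.
\end{proof}
This completes the proof of the proposition.
\end{proof}

\section{Fourier coefficients of $\cE$}\label{s:fourier}
In this section we compute $\Lambda_0$, and show that $\Lambda_{d_0}$ degenerates to it. We begin with a vanishing property, proved by the usual argument at an unramified place.

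\begin{lemma}\label{lem:vanish}
There is a closed invariant cone $\mathcal N\subset\f o$, over an algebraic closure of a completion of $F$, with the following properties.
\begin{enumerate}
\item If $\cF_{R,B}\ne0$ on $\cE$, then $B+\f r^\perp$ meets $\mathcal N$.
\item Every $B\in\mathcal N$ satisfies $B^{2n+\epsilon}=0$. In the odd case, $B^n\V$ lies in a maximal isotropic subspace belonging to a fixed one of the two families.
\end{enumerate}
In particular, for $j\geq1$ and anisotropic $w\in\W_j$, the $(V_j,\psi_w)$-coefficient vanishes on $\cE$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:vanish}]
Take $v\notin S$ at which $G$ splits. Then $\tau_v$ is induced from characters $\chi_i$ and $\omega\chi_i^{-1}$, $1\leq i\leq n$. So $\cL_v$ is the spherical constituent of the representation induced from the character $\otimes_i(\chi_i\circ\det)\otimes\omega$ of a parabolic subgroup $Q$ with Levi part $\GL_2^n\times Z$. Let $\mathcal N$ be the union of the conjugates of the nilradical of $Q$. Since $Q$ stabilizes a flag with $2n+\epsilon$ steps, (2) holds. If $(\cL_v)_{R,B}\ne0$, then $\psi_B$ is trivial on $R\cap{}^gQ$ for some $g$ (\cite{BZ76} Theorem~6.9). This is (1). Finally, if $\psi_B=\psi_w$ on $V_j$ then $B^{l+j}x_l$ is anisotropic. Thus $B^{2l+2j}\ne0$, whereas $2l+2j\geq2n+\epsilon$.
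\end{proof}

\begin{proposition}\label{prop:zero}
For $\xi\in\cE$ we have $\Lambda_0(\xi)=\int_{U'(\A)}\ell(u\xi)\,du$, as an iterated integral. If $f_v=\sh(\lambda_v)f_{t_v}$ for $v\in S$, then
\begin{align}\label{eq:zero}
\Lambda_0(\cE(f))=2^{-k}L^*\prod_{v\in S}\Lambda_{0,v}(f_v).
\end{align}
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:zero}]
For $0\leq j\leq r$ let $N^{[j]}$ be the stabilizer of $x_{-j}$ in $H_j\cap UN_M$, and $\Lambda^{[j]}=\cF_{V_jN^{[j]},E}$. Then $\Lambda^{[0]}=\Lambda_0$. Let $j<r$. We have
\[
N^{[j]}=\exp(x_{-j}\wedge\Y_{>j})\rtimes(H_{j+1}\cap UN_M),\qquad V_{j+1}=V_j\exp(x_{-j}\wedge\W_{j+1}).
\]
The coefficient along $V_j\exp(x_{-j}\wedge\Y_{>j})$ is the sum of the $(V_{j+1},\psi_w)$-coefficients over $w\in x_{-j-1}+\Y_{>j}+Fz$. By Lemma~\ref{lem:vanish} only isotropic $w$ contribute. The group $U_{j+1}=\exp(y_{j+1}\wedge(\Y_{>j+1}+Fz))$ permutes these simply transitively, and $H_{j+1}\cap UN_M=N^{[j+1]}U_{j+1}$. Unfolding gives
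\[
\Lambda^{[j]}(\xi)=\int_{U_{j+1}(\A)}\Lambda^{[j+1]}(u\xi)\,du.
\]
In the odd case $\Lambda^{[r]}=\ell$. The same holds in the even case, after expanding along $x_{-r}\wedge z$ and using the lemma once more. Since $U'=U_r\cdots U_1$, the first assertion follows.

Now apply \eqref{eq:GK}. Let $v\notin S$ and $u\in U'(F_v)-U'(\cO_v)$. In the notation of \eqref{eq:root}, some $|a_{i-1}/a_i|$ exceeds $1$, so $\ell_v(uf_v)=0$. This gives \eqref{eq:zero}.
\end{proof}

By Proposition~\ref{prop:local}, $\Lambda_0\ne0$. Since $\ell$ is an eigenfunctional of $\sh(\A^*)$, so is $\Lambda_0$. Let $\nu$ be the character with $\Lambda_0(\sh(\lambda)\xi)=\nu(\lambda)\Lambda_0(\xi)$. The next result is the main step.

\begin{proposition}\label{prop:limit}
Let $K$ be a compact open subgroup of the finite adelic points of $\cG$, which contains $\cG(\cO_v)$ for all $v\notin S$. There is a continuous seminorm $p$ on $\cE^K$ such that
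\begin{align}\label{eq:limit}
|\nu(\lambda)^{-1}\Lambda_{d_0}(\sh(\lambda)\xi)-2^\epsilon\Lambda_0(\xi)|\leq\|\lambda_\infty\|\,p(\xi)
\end{align}
for all $\xi\in\cE^K$, and all $\lambda\in F_S^*$ in a neighborhood of $0$ depending only on $K$.
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:limit}]
We first connect $R_d$ to $N_+$. Consider the abelian subalgebras
\[
\f x=\mathrm{span}\{y_j\wedge y_{-i}:0\leq i<j\leq r\},\qquad\f y=\mathrm{span}\{x_i\wedge x_{-j}:1\leq i\leq j\leq r,\ i\leq l\}.
\]
They do not depend on $d$, and
\[
\f n_+=\f r_d(>0)\oplus\f x,\qquad\f r_d=\f r_d(>0)\oplus\f y,\qquad[\f x,\f y]\subset\f r_d\cap\f m.
\]
Hence $\f r_d^{(j)}=\f r_d(\geq1-j)+\f o(\geq j+1)$ is a subalgebra for $0\leq j\leq r$, and $\psi_{E_d}$ is a character of the group $R_d^{(j)}$. We have $R_d^{(r)}=R_d$ and $R_d^{(0)}=N_+$. One passes from $R_d^{(j)}$ to $R_d^{(j-1)}$ by replacing $\f y(1-j)$ with $\f x(j)$. The pairing between these spaces does not depend on $d$, and it is triangular because
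\[
[E,x_i\wedge x_{-i'}]=x_{i-1}\wedge x_{-i'}+x_i\wedge x_{-i'-1}.
\]
Both spaces have dimension $r-j+1$, so \eqref{eq:exchange} applies. The only exception is $j=1$ in the odd case, where $\dim\f y(0)=r-1$.

\begin{claim}\label{cl:odd}
In the odd case \eqref{eq:exchange} also holds for $j=1$, on $\cE$.
\end{claim}
We prove this at the end. In the even case we make one more exchange. We replace the span of the $x_{i+1}\wedge x_{-i}$ by the span of the $y_i\wedge y_{-i}$, $1\leq i\leq r$. The pairing is again triangular, and this leads from $N_+$ to
\[
R^\sharp=N^\flat\exp(F\,x_1\wedge z)\exp(Fe).
\]
On the three factors, $\psi_{E_d}$ equals $\psi_E$, $1$ and $\exp(be)\mapsto\psi(db)$.

For $d=0$, each coefficient in this chain is an eigenfunctional of $\sh(\A^*)$, since \eqref{eq:exchange} can be inverted using \eqref{eq:dual}. So each has an analog of \eqref{eq:limit}, with its own character $\nu$. Denote the difference on the left-hand side by $\delta^\lambda(\xi)$. The Jacobians of $\sh(\lambda)$ do not depend on $d$, and the pairings are $\sh(\lambda)$-invariant. Hence the functionals $\delta^\lambda$ satisfy \eqref{eq:exchange} and \eqref{eq:dual}.

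Suppose the estimate holds for $CX$ and all $K$. By \eqref{eq:dual}, $\delta^\lambda(y\xi)$ vanishes unless $y$ is integral outside $S$ and lies in a fixed compact set at the finite places of $S$. By moderate growth, $|\delta^\lambda(y\xi)|\leq\|\lambda_\infty\|(1+\|y_\infty\|)^\kappa p'(\xi)$ for a continuous seminorm $p'$. By \eqref{eq:dual} again, multiplication by a polynomial in $y_\infty$ amounts to differentiating $\xi$. Thus the estimate holds for $CY$. It therefore suffices to treat the last group of the chain. By the Banach--Steinhaus theorem, we only need $\delta^\lambda(\xi)=O(\|\lambda_\infty\|)$ for each $\xi\in\cE^K$, on a neighborhood of $0$ independent of $\xi$.

In the odd case the last group is $N_+$. For suitable signs, $Y=\sum_{i=1}^{n-1}\pm y_i\wedge y_{-i}$ satisfies ${}^{\exp(dY)}E=E_d$, and $\exp(dY)$ normalizes $N_+$. Hence
\[
\nu(\lambda)^{-1}\cF_{N_+,E_{d_0}}(\sh(\lambda)\xi)=\cF_{N_+,E}(\exp(-d_0\lambda^2Y)\xi),
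\]
and the estimate is clear.

In the even case the last group is $R^\sharp$. The degree $\frac12$ part of $\f o$ is spanned by $x_1\wedge z$ and $y_0\wedge z$. So $g\mapsto\cF_{N^\flat,E}(g\xi)$ is an automorphic function on the Jacobi group of $\SL_2$, with a nontrivial central character. By \cite{Ik} it lies in the completed tensor product of the Weil representation on $\mathcal S(\A)$ with the $\widetilde{\SL}_2(\A)$-invariant space $\Theta$ spanned by the Fourier--Jacobi coefficients of $\cE$. Take the model in which $x_1\wedge z$ acts by characters, and evaluate the first factor at $0$. This gives $\vartheta_\xi\in\Theta$ (write $\xi$ as a finite sum of convolutions along the Heisenberg group), and all of $\Theta$ arises in this way. With a factor $\chi(\lambda)$ of absolute value $1$, independent of $d$ and $\xi$,
\begin{align}\label{eq:FJ}
\cF_{R^\sharp,E_d}(\sh(\lambda)\xi)=\chi(\lambda)|\lambda|^{1/2}\int_{F\backslash\A}\vartheta_\xi\left(\begin{pmatrix}1&b\\&1\end{pmatrix}\begin{pmatrix}\lambda\\&\lambda^{-1}\end{pmatrix}\right)\psi(-db)\,db.
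\end{align}
By (D2), the Fourier coefficients of $\Theta$ are supported on $d_0F^{*2}\cup\{0\}$.

We compute the exponent of the constant term. On $\ell$, $\sh(\lambda)$ acts with absolute value $|\lambda|^{n(2n-1)}$. The integral over $U'$ contributes $|\lambda|^{-(n-1)^2}$. The groups $Y$ in the chain lie in $\exp(\wedge^2\X)$ and have total dimension $n(n-1)/2+n-1$. So the exponent on $\cF_{R^\sharp,E}$ is
\[
n(2n-1)-(n-1)^2-n(n-1)-2(n-1)=1.
\]
By \eqref{eq:FJ}, the constant terms of $\Theta$ transform under a single character, of absolute value $|\lambda|^{1/2}$. Thus $\Theta$ is square-integrable. It lies in the discrete spectrum, because the unramified Hecke operators act by scalars modulo cusp forms.

A discrete genuine representation of $\widetilde{\SL}_2(\A)$ whose nonconstant Fourier coefficients lie in one square class consists of elementary theta series (\cite{GPS,Wa}). Only finitely many of these have a given level. Hence $\vartheta_\xi$ is the theta series of a function $\Phi=\Phi_S\otimes1_{\cO^S}\in\mathcal S(\A)$ for the quadratic form $d_0a^2$, and the level of $\Phi$ is bounded in terms of $K$. Up to a common factor, the values of \eqref{eq:FJ} at $d=d_0$ and $d=0$ are
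\[
\Phi_S(\lambda)+\Phi_S(-\lambda)\qquad\text{and}\qquad\Phi_S(0).
\]
Therefore $\delta^\lambda(\xi)=\Phi_S(\lambda)+\Phi_S(-\lambda)-2\Phi_S(0)=O(\|\lambda_\infty\|)$, as required.

\begin{proof}[Proof of Claim~\ref{cl:odd}]
Expand along $\f x(1)$. The rational points of $Y=\exp\f y(0)$ act freely on the characters which appear, with representatives $E_{d,c}=E_d+c\,x_{n-1}\wedge x_{-n}$. Thus
\begin{align}\label{eq:line}
\cF_{R_d^{(1)},E_d}(\xi)=\sum_{c\in F}\int_{Y(\A)}\cF_{N_+,E_{d,c}}(y\xi)\,dy.
\end{align}
For $B=E_{d,c}$, the map $B^{n-1}:\V(n-1)\to\V(0)$ is bijective, and
\begin{align}\label{eq:vector}
B^ny_n=(-1)^ny_0+c(x_0+dy_0).
\end{align}
Suppose $\cF_{N_+,B}\ne0$. Then $B+\f o(\geq0)$ meets $\mathcal N$, and contracting by $\sa(t)$ shows $B\in\mathcal N$. Since $B^{2n}=0$, the vector \eqref{eq:vector} is isotropic. So it is a multiple of $y_0$, which means $c=0$, or of $x_0$. Accordingly $B^n\V$ is $Fy_0+\V(<0)$ or $Fx_0+\V(<0)$. These subspaces lie in different families, so only one can occur. For $d=0$ only the first is possible, and $\Lambda_0\ne0$. Hence only $c=0$ contributes, for every $d$.
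\end{proof}
The proposition is proved.
\end{proof}

\section{Twisted Jacquet modules of $\cL_v$}\label{s:jacquet}
Fix a finite place $v$ and put $\cL=\cL_v$. The vanishing of a global Fourier coefficient does not in general imply that of the corresponding Jacquet module at a ramified place. We obtain the local vanishing from the action of $\SL_2$ found in Section~\ref{s:fourier}.

\begin{proposition}\label{prop:localvanish}
Let $w\in\W_j(F_v)$ be anisotropic. Assume that $j\geq1$, or that $m$ is even, $j=0$ and $(w,w)\notin2d_0F_v^{*2}$. Then $\cL_{V_j,\psi_w}=0$.
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:localvanish}]
The intertwining operator embeds $\cL$ in $I=\operatorname{Ind}_P^{\cG}\tau'$, with $\tau'$ irreducible and generic. The Whittaker functional of $\tau'$ takes $\xi(g)$ to $\Xi(g)=\ell_v(w_0g\xi)$.

\begin{claim}\label{cl:integral}
Assume in addition that $w=x_{-j}+dy_j$, or that $j=r+1$. If $\xi\in\cL$ and $\Xi$ has compact support on $V_j\cap\bar U$, then $\int_{V_j\cap\bar U}\Xi\,\psi_w^{-1}=0$.
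\end{claim}
We first deduce the proposition. Let $I^\circ$ be the space of sections supported in the open set $PH_jV_j$. This set consists of the $g$ with $g^{-1}\Y\cap\X_{>-j}=0$. A double coset $PgV_j$ contributes to the Jacquet module only if $\psi_w$ is trivial on $V_j\cap g^{-1}Ug$, that is, only if $\psi_w=\psi_B$ for some $B$ preserving $g^{-1}\Y$. But a power of such a $B$ takes any nonzero vector of $\X_{>-j}$ to an anisotropic vector. Hence $(I/I^\circ)_{V_j,\psi_w}=0$. By exactness, it suffices to show that every $\xi\in\cL\cap I^\circ$ vanishes in $I^\circ_{V_j,\psi_w}$.

This module is the space of sections of an $l$-sheaf on $(P\cap H_j)\backslash H_j$. The germ of $\xi$ at $h$ is the image in $\tau'_{V_j\cap M,\psi_{hw}}$ of
\[
\xi_h=\int_{V_j\cap\bar U}\xi(uh)\psi_{hw}^{-1}(u)\,du.
\]
If $j=r+1$ it vanishes by the claim. Let $j\leq r$. For each $i$, restriction of Whittaker functions embeds $\tau'_{V_i\cap M,E}$ in the functions on the mirabolic subgroup of $\GL(\Y_{\geq i})$ (\cite{CPS} Section~1).

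If $hw\notin\Y+Fz$, we may assume $hw=x_{-j}+dy_j$. The stabilizer of this vector in $P\cap H_j$ maps onto the mirabolic subgroup of $\GL(\Y_{\geq j})$. The claim, applied to the $H_j$-translates of $\xi$, shows that the germ is zero.

Suppose $hw\in\Y+Fz$, which happens only in the even case. For $h'$ near $h$ we have $\xi_{h'}=\xi_h$, and the $\X$-components of the $h'w$ fill a neighborhood of $0$ in $\X_{\leq-j}$. Regard $\tau'_{V_{j-1}\cap M,E}$ as an $l$-sheaf on $\X_{\leq-j}$, the dual of the unipotent radical of its mirabolic subgroup. By the previous case, $\xi_h$ vanishes on a punctured neighborhood of $0$. A section supported at $0$ is invariant under that unipotent radical, hence is zero by the embedding above. So the germ at $0$ vanishes too.

\begin{proof}[Proof of Claim~\ref{cl:integral}]
Let $\cF$ be $\cF_{N^\flat,E}$ in the odd case, where $N^\flat=R_0^{(1)}$, and $\cF_{R^\sharp,E}$ in the even case. By Proposition~\ref{prop:zero} and the exchanges, $\cF$ is the iterated integral of $\ell$ over $U\cap N^\flat$. So $\xi\mapsto\cF(w_0\xi)$ is nonzero and factorizable, and its factor at $v$ is the iterated integral
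\[
\mu(\xi)=\int_{\bar U\cap N^\flat}\Xi(u)\,du.
\]
The group $(\bar U\cap N^\flat)\exp(F_v\,x_1\wedge z)\exp(F_ve)$ is contained in $V_j\cap\bar U$, and $\psi_w$ is trivial on its first two factors. It suffices to show that the integral over this group vanishes, for all $\xi$ satisfying the hypothesis.

In the odd case $\cF$ is invariant under $\SL_2(F)$ and is an eigenfunctional of the torus of $\SL_2(F_v)$. The rational conjugates of this torus generate $\SL_2(F_v)$, so $\cF$ is $\SL_2(F_v)$-invariant. Thus $b\mapsto\mu(\exp(be)\xi)$ is constant. It has compact support, so it is zero.

In the even case, the integral of $\cF(w_0\exp(u\,x_1\wedge z)\xi)$ over $u\in\A$ is, by Fourier inversion in the Weil representation, the value at $w_0$ of the constant term of $\vartheta_\xi$. This is $\int_\A\Phi(a)\,da$. It follows that
\[
b\longmapsto\int_{F_v}\mu(\exp(u\,x_1\wedge z)\exp(be)\xi)\,du
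\]
is the Fourier transform of a measure supported on $d_0F_v^{*2}\cup\{0\}$. Since this function has compact support, the measure has a locally constant density. That density must vanish at $0$, and it vanishes at every other point outside $d_0F_v^{*2}$. Finally, $\psi_w(\exp(be))$ is $1$ if $j\geq1$, and $\psi(db)$ with $d\notin d_0F_v^{*2}$ if $j=0$.
\end{proof}
This finishes the proof.
\end{proof}

Put $\cJ=\cL_{\bar UN_M,E}$. It is finite dimensional. Let $\iota=\sh(-1)$, and let $\eta=\pm1$ be its eigenvalue on $\ell_v$.

\begin{proposition}\label{prop:unique}
In the odd case $\cL_{R_{d_0},E_{d_0}}$ is one dimensional. In the even case its $\eta$-eigenspace under $\iota$ is one dimensional.
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:unique}]
By Proposition~\ref{prop:localvanish}, the expansions in the proof of Proposition~\ref{prop:zero} have local versions: at each step the $l$-sheaf is supported on the orbit of isotropic vectors. They give $\cL_{R_0,E}\cong\cJ$. The root exchanges also hold locally. All these isomorphisms commute with $\iota$, and for $d=0$ they commute with $\sh(\lambda)$ up to fixed powers of $|\lambda|$.

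Next we bound the exponents of $\cJ$. Write $\mathrm e(\pi)$ for the real exponent of the central character of $\pi$. By the Geometric Lemma \cite{BZ77}, the normalized Jacquet module of $\mathrm I_v(1/2)$, along any parabolic subgroup with Levi part $\GL_{2n}\times Z$, is glued from representations $\pi_1\times\omega\pi_2^\vee$. Here $\pi_1\otimes\pi_2$ is a constituent of a Jacquet module of $\tau_v|\det|^{1/2}$. The exponent of such a piece is $2\mathrm e(\pi_1)-n$. The Langlands exponents of $\tau_v$ lie in $(-\frac12,\frac12)$, so by Casselman's criterion $\mathrm e(\pi_1)>0$ unless $\pi_1$ is a representation of $\GL_0$. Thus the exponent $-n$, which is that of $\ell_v$, occurs exactly once in $\cJ$. In the odd case let $\cL'$ be the conjugate of $\cL$ by a reflection of $\V$, and $\cJ'$ the corresponding module. The exponent $-n$ does not occur in $\cJ'$, since the piece with $\pi_1$ on $\GL_0$ appears only for the class of $P$.

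Consider the odd case. The group $\SL_2$ acts trivially on the finite dimensional space $\cL_{N^\flat,E}\cong\cJ$. So $\cJ$ has only the exponent of $\ell_v$, and $\dim\cL_{N^\flat,E}=1$. Proposition~\ref{prop:localvanish} holds for $\cL'$ as well, and the same argument gives $\cL'_{N^\flat,E}=0$.

Let $B\in\f o(-1)$ be such that $B^{n-1}:\V(n-1)\to\V(0)$ is bijective, and put $u=B^ny_n$. Conjugating by the centralizer of $\sa$, we see that $\cL[u]=\cL_{N_+,B}$ depends only on the orbit of $u$ under $F_v^*\cdot\SO(\V(0))$. The local form of \eqref{eq:line} says that $\cL_{R_d^{(1)},E_d}$ is the space of compactly supported sections of an $l$-sheaf on the line \eqref{eq:vector}, with stalks $\cL[u]$. For $d=0$ this line meets each anisotropic orbit in infinitely many points. Hence $\cL[u]=0$ for anisotropic $u$, and $\dim\cL[y_0]=1$. Similarly $\cL[x_0]\cong\cL'[y_0]=0$. For $d=d_0$ the line contains one multiple of $y_0$ and one of $x_0$. The result follows.

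In the even case $\cL_{N^\flat,E}$ is a representation of the Jacobi group. So it is the tensor product of the Weil representation and a genuine representation $\Theta_v$ of $\widetilde{\SL}_2$ \cite{MVW}. The Jacquet module of $\Theta_v$ is $\cJ$, up to a twist, and its Whittaker modules are the $\cL_{R_d,E_d}$, $d\ne0$. By Proposition~\ref{prop:localvanish} these vanish unless $d\in d_0F_v^{*2}$.

The only irreducible genuine representations with this property are the even and odd Weil representations $\omega^\pm$ of the form $d_0a^2$ (\cite{GPS,Wa}). They have different central characters, so $\Theta_v=\Theta^+\oplus\Theta^-$ accordingly. The representation $\omega^-$ is supercuspidal, while $\omega^+$ has one dimensional Jacquet and Whittaker modules. Hence $\cJ$ has a single exponent, $\dim\cJ=1$, and $\Theta^+\cong\omega^+$. Since $\iota$ acts through the center of $\widetilde{\SL}_2$, up to a fixed scalar, the $\eta$-eigenspace is the Whittaker module of $\Theta^+$.
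\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $\sigma'\in\Sigma$. At an Archimedean place, $\tau_v$ and $\omega_v$ determine the parameter of $\sigma'_v$ up to conjugation in $\mathrm{GSp}_{2n}(\mathbb C)$ or $\mathrm{GO}_{2n}(\mathbb C)$. An Archimedean $L$-packet has at most one $\psi_N$-generic member, which gives the assertion there.

Let $v$ be finite. Enlarge $S$ to contain $v$ and the ramification of $\sigma'$. At the other places of $S$ fix sections as in Proposition~\ref{prop:local}, on which the Bessel distributions of $\sigma'$ do not vanish. Then $\xi\mapsto\cW(\cD_{\sigma'}\xi)$ defines a functional $\Lambda'$ on $\cL_{R_{d_0},E_{d_0}}$, and the functions $g\mapsto\Lambda'(g\xi)$ belong to the Whittaker model of $\sigma'_v$. By Lemma~\ref{lem:RS} and Proposition~\ref{prop:local}, $\Lambda'$ is nonzero on the image of $f=\sh(\lambda)f_t$, for large $|t|$ and small $\lambda$. In the odd case $\Lambda'$ is unique up to a scalar by Proposition~\ref{prop:unique}. So $\sigma'_v$ does not depend on $\sigma'$.

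In the even case $f$ is invariant under conjugation by $\iota$, which is central in $M$. So $f$ is an eigenvector of $\iota$, and the eigenvalue is $\eta$ because $\Lambda_{0,v}(f)\ne0$. Hence $\Lambda'+\eta\Lambda'\circ\iota$ is nonzero. By Proposition~\ref{prop:unique} it does not depend on $\sigma'$, up to a scalar. The functions on $G$ that it defines lie in the sum of the Whittaker models of $\sigma'_v$ and $\sigma_v'^\theta$. Thus the set $\{\sigma'_v,\sigma_v'^\theta\}$ does not depend on $\sigma'$.

The generic spectrum is multiplicity free, so $\Sigma=\{\sigma\}$ in the odd case. In the even case the members of $\Sigma$ have bounded level and finitely many possible Archimedean components. So $\Sigma$ is finite.
\end{proof}

\section{Whittaker--Fourier coefficients}\label{s:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $S$ such that all members of the finite set $\Sigma$ are unramified outside $S$. Let $\xi$ be the image in $\cE$ of the section with components $f_{t_v}$, $v\in S$, and let $\lambda\in F_S^*$. By Lemma~\ref{lem:RS} and \eqref{eq:zero}, for large $|t_v|$ and small $\lambda_v$,
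\begin{align}\label{eq:ratio}
\frac{\Lambda_{d_0}(\sh(\lambda)\xi)}{\Lambda_0(\sh(\lambda)\xi)}=2^{k-1}\sum_{\sigma'\in\Sigma}c_{\sigma'}^{-1}\prod_{v\in S}\frac{\cB_{\sigma'_v}(\cA(\sh(\lambda_v)f_{t_v}))}{\Lambda_{0,v}(\sh(\lambda_v)f_{t_v})}.
\end{align}
At the finite places of $S$ fix $t_v$ so large that the local ratios are as close to $1$ as we wish, for all small $\lambda_v$ (Proposition~\ref{prop:local}). This determines a group $K$ fixing $\xi$. Then fix these $\lambda_v$ so small that Proposition~\ref{prop:limit} applies.

At the Archimedean places take $t_v=t$ and $\lambda_v=t^{-c}$. Both $p(\xi)$ and $|\Lambda_0(\xi)|^{-1}$ are $O(t^\kappa)$, with $\kappa$ independent of $c$. So for large $c$, the left-hand side of \eqref{eq:ratio} tends to $2^\epsilon$ as $t\to\infty$, by \eqref{eq:limit}. The Archimedean ratios on the right tend to $1$. We conclude that
\[
\sum_{\sigma'\in\Sigma}c_{\sigma'}^{-1}=2^{1+\epsilon-k}.
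\]
By Theorem~\ref{thm:rigid}, $\Sigma=\{\sigma\}$ in the odd case, and also in the even case if $\sigma^\theta\cong\sigma$.
\end{proof}

\section{The group $\SO_{2n}$}\label{s:SO}
\begin{proof}[Proof of Theorem~\ref{thm:SO}]
Cusp forms on $\SO_{2n}=Z\backslash G$ are the cusp forms on $G$ with $\omega=1$, and \eqref{eq:LM} is the same for both groups. If $\sigma^\theta\cong\sigma$, the result is contained in Theorem~\ref{thm:main}.

Assume $\sigma^\theta\not\cong\sigma$. Then $\sigma$ and $\sigma^\theta$ are distinct members of $\Sigma$. They have the same constant, because $\theta$ preserves $N$, $\psi_N$ and the measures. We now use Arthur's multiplicity formula for the generic parameter $\tau$ (\cite{Ar} Theorem~1.5.2; see also \cite{AG}, and \cite{AGIKMS,HD} for the results assumed in \cite{Ar}). It implies that at most two irreducible summands of the discrete spectrum, counted with multiplicity, have their local components in $\{\sigma_v,\sigma_v^\theta\}$ for all $v$. By Theorem~\ref{thm:rigid}, $\Sigma=\{\sigma,\sigma^\theta\}$. Theorem~\ref{thm:main} then gives $2c_\sigma^{-1}=2^{2-k}$, that is, $c_\sigma=2^{k-1}$.
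\end{proof}

\end{document}
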